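\documentclass[11pt,fleqn]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[boxed]{algorithm}
\usepackage[noend]{algorithmic}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\ED}{\mathsf{ED}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\mix}{\mathsf{mix}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\gram}[2]{#1\langle #2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Order-Optimal Codes for Insertions and Deletions,\\ or How to Synchronize in Batches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct binary codes that encode $n$ bits, correct any $k$ insertions and
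deletions, and have redundancy
\[
  O\big(k\log(2n/k)\big)
\]
for every $1\le k\le n$. Encoding and decoding are deterministic and take
polynomial time. The redundancy is optimal up to a constant factor, which
answers a question of Cheng, Jin, Li and Wu. In particular, an $\varepsilon$
fraction of insertions and deletions can be corrected efficiently at rate
$1-O(\varepsilon\log(1/\varepsilon))$, improving on
$1-O(\varepsilon\log^2(1/\varepsilon))$.

The main step locates a batch of block boundaries in the received word, knowing
only the average damage per block. It adapts the halving scheme that Andoni,
Kamma, Krauthgamer and Price designed for batch sparse recovery.
\end{abstract}

\section{Introduction}

In \emph{coding for insertions and deletions}, a message must be recovered from
a word that has lost some bits and gained others, at unknown places. Call one
insertion or deletion an \emph{edit}, and let $\ED(x,y)$ be the least number of
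edits that turn $x$ into $y$. A \emph{code} for message length $n$ and error
bound $k\in[n]$ has (a) an encoder $\Enc:\bits^n\to\bits^N$; and (b) a decoder
$\Dec$, such that for every message $\mu$,
\begin{equation}\label{eq:code}
  \Dec(y)=\mu \qquad\text{whenever}\qquad \ED(\Enc(\mu),y)\le k .
\end{equation}
The quantity to minimize is the \emph{redundancy} $N-n$. The code is
\emph{explicit} if both maps are computed deterministically in time polynomial
in $n$, with an exponent independent of $k$.

The packing and greedy arguments of Levenshtein~\cite{L66} show that the optimal
redundancy is $\Theta(k\log(2n/k))$. The best earlier explicit codes that we know
of have redundancy $O(k\log^2(2n/k))$, due independently to Cheng, Jin, Li and
Wu~\cite{CJLW22} and to Haeupler~\cite{H19}, or $O(k\log n)$~\cite{CJLW22}. The
second bound is optimal for $k\le n^{1-\Omega(1)}$, and Cheng et al.\ ask whether
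optimal redundancy can be attained for all $k$. The remaining range includes the
classical case of a small constant fraction $\varepsilon$ of errors. There these
codes have rate $1-O(\varepsilon\log^2(1/\varepsilon))$, while the optimum is
$1-\Theta(\varepsilon\log(1/\varepsilon))$.

\paragraph{Document Exchange.}
Both constructions go through the following communication problem.

\begin{definition}
In \emph{document exchange}, Alice holds $x\in\bits^n$, Bob holds $y$ with
$\ED(x,y)\le k$, and both know $n$ and $k$. Alice sends a single message, the
\emph{sketch}, from which Bob must recover $x$.
\end{definition}

The standard protocols refine a partition of $x$ through about $L=\log(n/k)$
levels. At each level Bob corrects $O(k)$ wrong hash values, and uses them to
find the pieces of $x$ inside $y$. Correcting $k$ adversarial errors exactly
costs $\Omega(kL)$ bits, which explains the total of $kL^2$. An optimal protocol
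can afford only a constant number of such corrections.

\paragraph{Synchronization and Batch Recovery.}
Place a \emph{marker} in $x$ once every $\mathrm{poly}(n/k)$ positions, and ask
only that Bob find the approximate position of most markers in $y$. The number
of edits near an average marker is known, but a given marker may have suffered
many more. Andoni, Kamma, Krauthgamer and Price~\cite{AKKP18} face the same
situation when recovering vectors that are sparse only on average. In each round
their algorithm settles half of the remaining vectors and doubles the number of
measurements of the others, so all rounds cost the same. The error tolerated per
vector doubles as the number of vectors halves, so all rounds also contribute
the same error.

We run this schedule on the markers. The algorithm of~\cite{AKKP18} is adaptive,
necessarily so when each measurement involves a single vector, whereas Alice
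never learns which markers remain. She therefore measures all of them, and adds
the results into a table that is large enough only for the remaining ones. Bob
subtracts his estimates for the markers he has already placed. The subtraction
leaves noise, but he needs only to tolerate it, and never to correct it. As a
result a round costs $O(k)$ bits.

\subsection{Main Result}

Our main result gives explicit codes of optimal redundancy, up to a constant
factor, over the whole range of parameters.

\begin{theorem}\label{th:main}
For every $n$ and $k\in[n]$ there is an explicit binary code that
satisfies~\eqref{eq:code} and has redundancy $O(k\log(2n/k))$.
\end{theorem}

\paragraph{Codes and Generic Strings.}
The code is derived from a document exchange protocol for \emph{generic} strings
(Definition~\ref{def:generic}). All but a $1/n$ fraction of strings are generic,
and the encoder can make any message generic by adding a mask with a short
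description.

\begin{theorem}\label{th:exchange}
Let $n$ be a power of two and $k\in[n]$. There is a deterministic polynomial-time
document exchange protocol with a sketch of $O(k\log(2n/k))$ bits that succeeds
for every generic $x\in\bits^n$ and every $y$ with $\ED(x,y)\le k$.
\end{theorem}

\subsection{Related Work}

\paragraph{Codes for Edits.}
Schulman and Zuckerman~\cite{SZ99} gave the first asymptotically good explicit
codes. Rate $1-\tilde O(\sqrt\varepsilon)$ was reached by Guruswami and
Wang~\cite{GW17} for deletions, and by Guruswami and Li~\cite{GL16} for edits.
Over large alphabets, the synchronization strings of Haeupler and
Shahrasbi~\cite{HS21} approach the Singleton bound. For constant $k$,
see~\cite{BGZ18,SB21}.

\paragraph{Document Exchange.}
Orlitsky~\cite{O91} obtained sketches of optimal length without a polynomial
time bound. Irmak, Mihaylov and Suel~\cite{IMS05} gave an efficient randomized
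multi-level protocol, and Haeupler~\cite{H19} gave one of optimal length. The
guarantee of a randomized protocol is for a string $y$ chosen independently of
its coins, so it does not yield~\eqref{eq:code}.

The closest work to ours is the $O(k\log n)$-bit protocol of~\cite{CJLW22} for
random strings. We take from it the masking of the message and the two-stage
plan of Section~\ref{sec:exact}: linked records of content-defined pieces,
followed by a constant number of levels with short hashes. Its records name
pieces by $\Theta(\log n)$ bits, so that names are unique in all of $x$. Our
synchronization step is what allows names of $O(\log(2n/k))$ bits. Bounding wrong
matches through monotone self-matchings comes from~\cite{HS21,CJLW22,H19}.

\paragraph{Linear Sketches.}
Our measurements are weighted versions of the signed counters
of~\cite{AMS99,CCF04}. Subtracting the known part of a signal from a
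non-adaptive sketch is common in sparse recovery, see e.g.~\cite{GLPS12}.

\section{Preliminaries}

Logarithms are to base two. Strings are indexed from $0$, and $z[i,j)$ is the
substring at positions $i,\ldots,j-1$. We use four known tools.

\begin{theorem}[\cite{SZ99}]\label{th:SZ}
For all $m,k$ there is a binary code with $m$ message bits and length $O(m+k)$
that corrects $k$ edits, with deterministic polynomial-time encoding and decoding.
\end{theorem}

\begin{theorem}[\cite{NN93}]\label{th:bias}
One can construct in polynomial time a multiset of $\mathrm{poly}(n)$ strings in
$\bits^n$ on which every nonempty parity, viewed as a $\pm1$ function, has mean
at most $n^{-6}$ in absolute value.
\end{theorem}

The next theorem follows by taking powers of the $8$-regular
Margulis--Gabber--Galil expander.

\begin{theorem}[{\cite{GG81}; see \cite[Section 8]{HLW06}}]\label{th:expander}
For every perfect square $V$ and integer $L\ge1$, one can construct in time
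$\mathrm{poly}(V,2^L)$ permutations $\pi_1,\ldots,\pi_d$ of $[V]$, where $d$ is a
power of two and $2^L\le d\le2^{O(L)}$, with the following property. The matrix
$A_{vv'}=\Pr_j[\pi_j(v)=v']$ is within $2^{-L}$, in operator norm, of the matrix
whose entries all equal $1/V$.
\end{theorem}

The last tool is syndrome decoding of algebraic geometry codes. It is usually
stated for special lengths, so we include a derivation for all lengths.

\begin{theorem}[\cite{GS96,SAKSD01,SV90}]\label{th:hamming}
A vector of $N$ symbols, each of $a\ge1$ bits, has a \emph{syndrome} of
$O(t(a+\log(2+N/t)))$ bits that determines it given any vector within Hamming
distance $t$. Both the syndrome and the recovery take deterministic polynomial time.
\end{theorem}

\begin{proof}
We may assume $t\ge2$ and $N>16t$. Let $\rho\in[N/t,2N/t)$ be a power of two.
Level $i$ of the Garcia--Stichtenoth tower over $\mathbb F_{\rho^2}$ has genus
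$g\le\rho^i$, a rational place $P_\infty$, and $\rho^i(\rho-1)$ rational
evaluation places~\cite{GS96}. The evaluations of the Riemann--Roch spaces
$\mathcal L(mP_\infty)$ are computable in polynomial time~\cite{SAKSD01}.
Translating the last variable by elements of $\mathbb F_\rho$ gives a group of
automorphisms that fixes $P_\infty$ and acts freely on the evaluation places.
Choose $i$ and a subgroup $\Gamma$ so that the number of orbits lies in $[N,2N)$.
Then $g/|\Gamma|\le 2N/(\rho-1)\le3t$.

For $m\le11t$, let $\mathcal V_m$ consist of the $\Gamma$-invariant functions in
$\mathcal L(m|\Gamma|P_\infty)$, viewed as functions on orbits. A nonzero member
has at most $m$ zeros, so $\dim\mathcal V_m\le m+1$. In characteristic two, an
involution fixes a subspace of at least half the dimension, so
$\dim\mathcal V_m\ge(m|\Gamma|-g+1)/|\Gamma|>m-3t$. Moreover, if $m\ge6t+s$ then
$\mathcal V_m$ attains any prescribed values on $s$ orbits. To see this, use
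Riemann--Roch to put the value at one place of each orbit and zero at its other
places, and sum over $\Gamma$.

Split each symbol into field elements, and treat each resulting vector
separately, padded with zeros. Its syndrome lists its inner products with a
basis of $\mathcal V_{11t}$, so the receiver learns these products for the error
vector $e$. He finds a nonzero $f\in\mathcal V_{4t}$ with $\langle e,fh\rangle=0$
for all $h\in\mathcal V_{7t}$. By interpolation, this condition says exactly that
$f$ vanishes on the support of $e$, and such an $f$ exists as
$\dim\mathcal V_{4t}>t$. By interpolation again, $e$ is the only vector with the
given syndrome that is supported on the at most $4t$ zeros of $f$.
\end{proof}

\paragraph{Parameters.}
Until Section~\ref{sec:code}, $n$ and $k\le n$ are powers of two; rounding $k$ up
is harmless. Let $L$ be the least power of $4$ that is at least
$\max\{L_0,\log(n/k)\}$, and set
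\[
  \Delta=2^{C_0L},\qquad w=256\log\Delta .
\]
The absolute constant $C_0\ge4$ is a power of two, fixed in
Section~\ref{sec:coarse}. The constant $L_0$ is chosen afterwards, so we may
assume that $L$ is sufficiently large. We also assume that $n$ exceeds a
sufficiently large constant, since otherwise Alice can send $x$. Note that
$n\le k2^L$, $L=O(\log(2n/k))$, $w=O(L)$ and $2^{O(L)}=\mathrm{poly}(n)$.
The \emph{gram} of a string $z$ at $i$ is $\gram zi=z[i,i+w)$, and it exists for
$0\le i\le|z|-w$.

\begin{definition}\label{def:generic}
A \emph{self-matching} of $x$ is a sequence $(i_1,j_1),\ldots,(i_r,j_r)$,
strictly increasing in both coordinates, with $i_t\ne j_t$ and $x[i_t]=x[j_t]$
for all $t$. Its \emph{cost} is
$\sum_{t<r}\log\big((i_{t+1}-i_t)(j_{t+1}-j_t)\big)$. The string $x\in\bits^n$ is
\emph{generic} if every self-matching with $r_0=6\log n$ pairs has cost greater
than $r_0/16$.
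\end{definition}

Genericity can be tested in polynomial time by dynamic programming. Cutting a
self-matching of a generic string into runs of $r_0$ pairs shows that its number
of pairs $r$ satisfies
\begin{equation}\label{eq:generic}
  r\le16\cdot\cost+6\log n .
\end{equation}

\begin{lemma}\label{l:mask}
All but a $1/n$ fraction of the strings in $\bits^n$ are generic. For every
$z\in\bits^n$, some string $\nu$ in the multiset of Theorem~\ref{th:bias} makes
$z\oplus\nu$ generic.
\end{lemma}

\begin{proof}
We have $\sum_{i,j\ge1}(ij)^{-4}=\zeta(4)^2<2^{1/4}$. Hence the sum of
$2^{-4\cost}$ over all increasing sequences of $r_0$ pairs is at most
$n^22^{r_0/4}$, and at most $n^22^{r_0/2}=n^5$ of them have cost at most $r_0/16$.
An increasing partial map without fixed points has no cycles, so the $r_0$
equations $x[i_t]=x[j_t]$ are linearly independent. They all hold with
probability $n^{-6}$ for uniform $x$, and with probability at most $2n^{-6}$ for
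$x=z\oplus\nu$ with random $\nu$. A union bound gives both statements.
\end{proof}

From now on $x$ is generic.

\begin{lemma}\label{l:repeats}
Suppose $\gram x{i_t}=\gram x{j_t}$ and $i_t\ne j_t$ for $t\in[r]$, where both
$i_t$ and $j_t$ increase by at least $w$ at every step. Then $r\le k/\Delta$, and
$r=0$ if $k\le\Delta^2$.
\end{lemma}

\begin{proof}
The grams give a self-matching with $rw$ pairs. Since
$\log g\le4\log\Delta+g/\Delta^4$ for every gap $g$, its cost is at most
$rw/32+2n/\Delta^4$. By~\eqref{eq:generic} and $n\le k\Delta$,
\[
  r\le\frac{64n/\Delta^4+12\log n}{w}
   \le\frac{k}{4\Delta^3}+\frac{\log(k\Delta)}{20\log\Delta}.
\]
This is below $1$ if $k\le\Delta^2$, and otherwise it is at most
$k/(4\Delta^3)+\sqrt k/2\le k/\Delta$.
\end{proof}

\paragraph{The Edit Path.}
For the analysis, fix a monotone lattice path from $(0,0)$ to $(n,|y|)$ that
witnesses $\ED(x,y)\le k$. A diagonal step consumes equal bits of $x$ and $y$.
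Each of the at most $k$ other steps is an edit, and consumes one bit of one
string. For $0\le p\le|y|$, let $\iota(p)$ be the least $q$ such that $(q,p)$ is
on the path.

\section{Approximate Batch Synchronization}\label{sec:coarse}

We first prove a weaker form of Theorem~\ref{th:exchange}, in which Bob only cuts
$y$ into pieces that resemble the blocks of $x$. Write $x=X_1\cdots X_M$, with
blocks of length $\Delta$ if $k>\Delta^2$, and with a single block otherwise. In
both cases $M\le k$ and the blocks have length at most $\Delta^3$. A \emph{trim}
adds or removes a prefix or a suffix of a string.

\begin{theorem}\label{th:coarse}
From $y$ and a sketch of $O(kL)$ bits, Bob can compute strings $Y_1,\ldots,Y_M$
with $|Y_a|\le2|X_a|$, such that $X_1,\ldots,X_M$ can be turned into
$Y_1,\ldots,Y_M$ by $O(k)$ edits and $2M$ trims of total length $O(kL^{12})$.
Both parties run in deterministic polynomial time.
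\end{theorem}

With a single block take $Y_1=y$. So assume $k>\Delta^2$. Marker $a\in[M-1]$ is
at position $c_a=a\Delta$ of $x$. It is \emph{regular} if the grams starting
within distance $\Delta/4$ of $c_a$ are distinct. By Lemma~\ref{l:repeats}, at
most $k/\Delta$ markers are irregular. Bob maintains a position $p_a$ in $y$ for
each marker, whose \emph{error} is $\err_a=|\iota(p_a)-c_a|$.

There is one round for each power of two $\ell$ from $\Delta/2^L$ to $\Delta/8$,
in increasing order. Set
\begin{equation}\label{eq:params}
  K=kL^{11},\qquad b=L^{18},\qquad F=K/\ell,\qquad H=\ell/b,\qquad \gamma=1/800 .
\end{equation}
In round $\ell$ every marker gets $H$ measurements, and all but $O(F)$ markers
will end with error $O(\ell)$. Thus $H$ doubles while $F$ halves, as
in~\cite{AKKP18}. Note that $F\ge k/\Delta$ and $\ell\ge w$.

\paragraph{The Measurements.}
In each round Alice chooses, for each marker, functions $\beta_a:\bits^w\to[H]$
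and $\sigma_a:\bits^w\to\{\pm1\}$. For a string $z$ and $0\le p\le|z|$, define
\[
  S_a(z,p)=\sum_{i:\,|i-p|<\ell}\Big(1-\frac{|i-p|}{\ell}\Big)\,
     \sigma_a(\gram zi)\,\mathbf e_{\beta_a(\gram zi)}\ \in\mathbb R^H ,
\]
where $\mathbf e_h$ is a standard basis vector and the sum is over existing
grams. We call these grams the \emph{window} at $p$. A typical coordinate has
size about $\sqrt b$, far more than the effect of one edit. The linear weights
ensure that a slightly misplaced marker leaves only a slight residue. We compare
such vectors by
\[
  \norm v_*=\frac1H\sum_{h\in[H]}\min\big\{|v_h|/\sqrt b,\,1\big\},
\]
which obeys the triangle inequality and is at most $\norm v_1/(H\sqrt b)$.

\paragraph{The Table.}
Let $V$ be the perfect square in $\{FL^6,2FL^6\}$, and take the permutations of
Theorem~\ref{th:expander}, indexed by the field $\mathbb F_d$. Fix $C_0$ large
enough that $d^2$ divides $H$ in every round. Associate with each $h\in[H]$ a
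pair $(\xi_h,\eta_h)\in\mathbb F_d^2$, using all pairs equally often. Since
$M\le2^LV$, the markers can be given distinct labels $(v_a,i_a)$, where
$v_a\in[V]$ and $i_a$ is one of $2^L$ fixed elements of $\mathbb F_d$.
Measurement $h$ of marker $a$ is assigned to the counter
\[
  \kappa(a,h)=\big(h,\ \pi_{\xi_h+\eta_hi_a}(v_a)\big)\in[H]\times[V].
\]
Write $a\sim_ha'$ if $a\ne a'$ and $\kappa(a,h)=\kappa(a',h)$. Alice sends her
functions, and for every counter $\kappa$ she sends the sum $Z_\kappa$ of the
values $S_a(x,c_a)_h$ assigned to it.

Bob runs Algorithm~\ref{alg:sync}. Its line~\ref{l:match} is a dynamic program.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\STATE set $p_a\leftarrow0$ for every marker $a$.
\FOR{$\ell=\Delta/2^L,\ 2\Delta/2^L,\ \ldots,\ \Delta/8$}
\STATE for all $a,h$, set $(\hat S_a)_h\leftarrow Z_{\kappa(a,h)}-\sum_{a'\sim_ha}S_{a'}(y,p_{a'})_h$.
\STATE match as many markers $a$ as possible to positions $p'_a$ in $y$, subject to
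  $\norm{\hat S_a-S_a(y,p'_a)}_*\le2\gamma$, and to $p'_{a'}\ge p'_a+4\ell$ for matched $a<a'$. \label{l:match}
\FORALL{matched $a$ with $|p'_a-p_a|>5\ell$}
\STATE $p_a\leftarrow p'_a$ \COMMENT{the other markers keep their earlier positions}
\ENDFOR
\ENDFOR
\RETURN $p_1,\ldots,p_{M-1}$.
\end{algorithmic}
\caption{Batch Synchronization}
\label{alg:sync}
\end{algorithm}

\subsection{Choosing the Measurements}

Fix a round. A pair $(a,q)$, with $0\le q\le n$, is \emph{deceptive} if $a$ is
regular, the windows of $x$ at $c_a$ and at $q$ have no gram in common, and yet
$\norm{S_a(x,c_a)-S_a(x,q)}_*\le4\gamma$.

\begin{lemma}\label{l:seeds}
Alice can find in polynomial time functions $\beta_a,\sigma_a$, described by
$O(L)$ bits per marker, such that
\begin{enumerate}
\item $\norm{S_a(x,q)-S_a(x,c_a)}_2\le w|q-c_a|/\sqrt\ell$ whenever $a$ is regular and $|q-c_a|\le\ell$; and
\item no sequence of $F$ deceptive pairs is strictly increasing in both coordinates.
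\end{enumerate}
\end{lemma}

\begin{proof}
We take $\beta_a$ from a pairwise independent family and $\sigma_a$ from a
$16$-wise independent family. Both have size $2^{O(w)}$, so they can be
enumerated. Irregular markers get arbitrary functions. Let $a$ be regular.

Consider $\ell$ grams starting within distance $\ell/2$ of $c_a$. Call $h$
\emph{full} if $\beta_a$ maps at least $b/2$ of them to $h$. By Chebyshev's
inequality each $h$ is full with probability at least $1-4/b$. Fix $\beta_a$ with
at least $H/2$ full coordinates.

Call $\sigma_a$ \emph{smooth} if item~1 holds for $a$. For
$c_a-\ell\le q<c_a+\ell$, the vector $\nabla_q=S_a(x,q+1)-S_a(x,q)$ involves
$2\ell$ distinct grams with weights $\pm1/\ell$, so
$\mathbb E\norm{\nabla_q}_2^2=2/\ell$. Therefore
\[
  R=\sum_{j=1}^{\ell}\frac{\norm{\nabla_{c_a+j-1}}_2+\norm{\nabla_{c_a-j}}_2}{j}
  \qquad\text{satisfies}\qquad
  \mathbb ER\le2(1+\ln\ell)\sqrt{2/\ell}\le\frac{w}{2\sqrt\ell}.
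\]
The left side of item~1 is at most $|q-c_a|R$. By Markov's inequality, at least
half of the family is smooth.

Next fix $q$ whose window has no gram in common with the window at $c_a$, and let
$D=S_a(x,c_a)-S_a(x,q)$. Each $D_h$ is a weighted sum of signs, different
coordinates use different signs, and a full coordinate has variance
$s_h^2\ge b/8$. Let $\psi(z)=z^2-z^4/6$, and let $Q$ be the average of
$\psi(D_h/s_h)$ over $H/2$ full coordinates. As $\mathbb ED_h^4\le3s_h^4$, we have
$\mathbb EQ\ge1/2$. For fully independent signs the terms of $Q$ are independent,
and have bounded fourth moments by Khintchine's inequality. Hence
$\mathbb E(Q-\mathbb EQ)^4=O(H^{-2})$. This is the expectation of a polynomial of
degree $16$, so it is the same for our family. Thus $Q\ge1/4$ except with
probability $O(H^{-2})$.

We have $\psi\le3/2$ everywhere and $\psi\le1/16$ on $[-1/4,1/4]$. So if
$Q\ge1/4$, at least $H/16$ full coordinates have $|D_h|>s_h/4>\sqrt b/12$, and
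$\norm D_*>1/192>4\gamma$. Consequently $(a,q)$ is deceptive with probability
$O(H^{-2})$, even conditioned on smoothness.

Now draw smooth functions independently for the regular markers. Since
$FH=k/L^7$ and $Mn\le4^Lk^2/\Delta$, the expected number of sequences violating
item~2 is at most
\[
  \binom MF\binom{n+1}F\,O(H^{-2})^F
  \le O\Big(\frac{Mn}{F^2H^2}\Big)^F
  \le O\Big(\frac{4^LL^{14}}{\Delta}\Big)^F<1 .
\]
With some of the functions fixed, this expectation is a sum, over increasing
sequences, of products of known probabilities. Dynamic programming computes it
exactly. Alice fixes the functions one at a time without increasing it.
\end{proof}

\subsection{Controlling the Error and the Sketch Length}

We begin with the length of the sketch.

\begin{claim}\label{c:length}
Each round uses $O(k)$ bits.
\end{claim}

\begin{proof}
There are $VH\le2KL^6/b=2k/L$ counters. Markers with the same $i_a$ never share
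a counter, so each counter is a multiple of $1/\ell$ of magnitude at most
$2^L\ell$, and takes $O(L)$ bits. The functions take $O(ML)=O(k)$ bits.
\end{proof}

The next two claims bound the collisions in the table and the effect of edits.

\begin{claim}\label{c:mix}
For every set $T$ of $F$ markers and every $u\in[0,1]^{M-1}$,
\[
  \mix(u,T):=\sum_{a\in T}\sum_{a'}u_{a'}\Pr_{h\in[H]}[a\sim_ha']
  \ \le\ 2(\norm u_1+F)/L^6 .
\]
\end{claim}

\begin{proof}
The probability is $0$ if $i_a=i_{a'}$. Otherwise the two permutation indices are
independent and uniform, so it equals $(AA^\intercal)_{v_av_{a'}}$. As $A$ is
doubly stochastic, $AA^\intercal$ is within $4^{-L}$ of the uniform matrix. Map
$u$ and the indicator of $T$ to $\mathbb R^V$ by adding the entries with equal
$v_a$. This preserves their $\ell_1$ norms, and increases their $\ell_2$ norms by
a factor of at most $2^{L/2}$. Hence
$\mix(u,T)\le\norm u_1F/V+2^{-L}\sqrt{\norm u_1F}$, which implies the claim.
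\end{proof}

For a point $P$ of the edit path, let $e(P)$ count the edits among the $10\ell$
steps before $P$ and the $10\ell$ steps after it. Call $P$ \emph{quiet} if
$3w\,e(P)\le\gamma H\sqrt b$. We will use that, by~\eqref{eq:params},
\begin{equation}\label{eq:noise}
  wk/(H\sqrt b)=wF/L^2=O(F/L).
\end{equation}

\begin{claim}\label{c:quiet}
Let $P=(q,p)$ and $(q',p')$ be points of the edit path.
\begin{enumerate}
\item $\norm{S_a(x,q)-S_a(y,p)}_1\le3w\,e(P)$ for every $a$. In particular, if
$P$ is quiet then $\norm{S_a(x,q)-S_a(y,p)}_*\le\gamma$.
\item In a set of points that are pairwise at least $4\ell$ steps apart, the
values $e(\cdot)$ sum to at most $6k$, and fewer than $F$ points are not quiet.
\item If $P$ is quiet and one of $|q-q'|$, $|p-p'|$ is at most $9\ell$, then these
two distances differ by less than $\ell/2$.
\end{enumerate}
\end{claim}

\begin{proof}
Item~1 is immediate if $e(P)\ge\ell$, because both vectors have $\ell_1$ norm at
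most $\ell$. Otherwise the steps counted in $e(P)$ cover both windows. Apply
their edits one at a time. An edit destroys at most $w$ grams, creates at most
$w$, and changes the weights of at most $2\ell+1$ others by at most $1/\ell$
each. Its effect in $\ell_1$ is thus at most $3w$.

In item~2 each edit is counted at most six times, and the second assertion
follows from~\eqref{eq:noise}. For item~3, note that $e(P)<\ell/2$. Walking
$10\ell$ steps from $P$ therefore changes both coordinates by more than $9\ell$.
So $(q',p')$ is within $10\ell$ steps, and the distances differ by at most $e(P)$.
\end{proof}

Call a marker \emph{polluted} if $\norm{\hat S_a-S_a(x,c_a)}_*>\gamma$. The next
lemma replaces adaptivity. It says that the table serves almost every marker,
although it has only $O(FL^6)$ counters for each $h$.

\begin{lemma}\label{l:polluted}
If $\sum_a\min\{\err_a,\ell\}\le168LK$ at the start of round $\ell$, then fewer
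than $F$ markers are polluted in this round.
\end{lemma}

\begin{proof}
Let $D_a=S_a(x,c_a)-S_a(y,p_a)$. Coordinate $h$ of $\hat S_a-S_a(x,c_a)$ equals
$\sum_{a'\sim_ha}(D_{a'})_h$. We split $D_a=D'_a+D''_a$ into a part due to
misplacement and a part due to edits. If $a$ is regular and $\err_a\le\ell$, let
\[
  D'_a=S_a(x,c_a)-S_a(x,\iota(p_a)),\qquad u_a=\min\{1,\ w\cdot\err_a/\ell\}.
\]
Otherwise let $D'_a=D_a$ and $u_a=1$. For markers of the first kind, the points
$(\iota(p_a),p_a)$ are at least $\Delta-2\ell\ge4\ell$ steps apart. So
Claim~\ref{c:quiet} gives $\sum_a\norm{D''_a}_1\le18wk$. Put
$\delta_{a,h}=\min\{|(D'_a)_h|/\sqrt b,1\}$. By Lemma~\ref{l:seeds}(1), the
identity $bH=\ell$, and the hypothesis,
\begin{equation}\label{eq:u}
  \frac1H\sum_h\delta_{a,h}^2\le u_a^2,\qquad
  \norm u_1\le\frac w\ell\cdot168LK+\frac k\Delta=O(L^2F).
\end{equation}

Suppose that $T$ is a set of $F$ polluted markers, and consider the terms $(a,h)$
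of $\sum_{a\in T}\norm{\hat S_a-S_a(x,c_a)}_*$. The terms whose counter is shared
with another member of $T$ contribute at most $\mix(\mathbf 1_T,T)$. The other
terms have distinct counters, so each pair $(a',h)$ affects at most one of them.
Writing $I=\{(a',h):a'\sim_ha\text{ for some }a\in T\}$, we get
\[
  \gamma F<\mix(\mathbf 1_T,T)+\frac{18wk}{H\sqrt b}+\frac1H\sum_{(a',h)\in I}\delta_{a',h}.
\]
The first two terms are $O(F/L)$, by Claim~\ref{c:mix} and~\eqref{eq:noise}. In
the third, markers with $u_{a'}=0$ contribute nothing, and for the rest
$\delta_{a',h}\le L^3u_{a'}+\delta_{a',h}^2/(L^3u_{a'})$. By~\eqref{eq:u} and
Claim~\ref{c:mix}, the third term is thus at most
\[
  L^3\,\mix(u,T)+\norm u_1/L^3=O(F/L).
\]
The implied constants depend only on $C_0$, so this is a contradiction for large $L$.
\end{proof}

A marker \emph{succeeds} in a round if it is matched, the point
$(\iota(p'_a),p'_a)$ is quiet, and $|\iota(p'_a)-c_a|<2\ell$.

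\begin{lemma}\label{l:success}
If fewer than $F$ markers are polluted in round $\ell$, then all but $7F$ markers
succeed. The error of a marker that succeeds does not increase in this round,
and is at most $8\ell$ at its end.
\end{lemma}

\begin{proof}
For each marker pick a point $(c_a,p^*_a)$ on the path. By
Claim~\ref{c:quiet}(2), all but $2F$ markers are unpolluted and have a quiet
point. By items 1 and 3 of that claim, their positions $p^*_a$ are feasible in
line~\ref{l:match}. So Bob leaves at most $2F$ markers unmatched.

For a matched marker let $q_a=\iota(p'_a)$. Discard the markers that are
polluted, are irregular, or have $(q_a,p'_a)$ not quiet. There are at most $F$ of
each kind. The remaining markers satisfy
\[
  \norm{S_a(x,c_a)-S_a(x,q_a)}_*\le\gamma+2\gamma+\gamma ,
\]
and by Claim~\ref{c:quiet}(3) their positions $q_a$ increase by more than
$3.5\ell$ at each step. Consider those with $|q_a-c_a|\ge2\ell$. If the windows
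at $c_a$ and $q_a$ share a gram, it occurs at two different positions, and
Lemma~\ref{l:repeats} bounds the number of such markers by $k/\Delta\le F$.
Otherwise $(a,q_a)$ is deceptive, which by Lemma~\ref{l:seeds}(2) happens fewer
than $F$ times. In total at most $7F$ markers fail.

Now let $a$ succeed, let $p_a$ be its old position, and apply
Claim~\ref{c:quiet}(3). If $p_a$ is kept, then $|\iota(p_a)-q_a|<5.5\ell$, so the
error is below $8\ell$. If $p_a$ is replaced, then $|\iota(p_a)-q_a|>4.5\ell$, so
the error drops from above $2.5\ell$ to below $2\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:coarse}]
There are fewer than $L$ rounds, so Claim~\ref{c:length} bounds the sketch. Let
$\Psi_t=\sum_a\min\{\err_a,8\ell\}$ after the $t$th round, where $\ell$ is the
parameter of that round. We show by induction that at most $7F$ markers fail in
the $t$th round, and that $\Psi_t\le168tK$.

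In the first round $M\ell\le k$, so Lemmas~\ref{l:polluted} and~\ref{l:success}
apply, and $\Psi_1\le8k$. In a later round they apply by the bound on
$\Psi_{t-1}$. A marker that succeeds in both this round and the previous one
contributes no more to $\Psi_t$ than to $\Psi_{t-1}$. There are at most $7F+14F$
other markers, so
\[
  \Psi_t\le\Psi_{t-1}+8\ell\cdot21F=\Psi_{t-1}+168K .
\]
After the last round we therefore have $\sum_a\min\{\err_a,\Delta\}=O(LK)$.

Put $p_0=0$ and $p_M=|y|$. These correspond to the two ends of the path, and have
error zero. Bob takes $Y_a=y[p_{a-1},p_a)$ if $0\le p_a-p_{a-1}\le2\Delta$, and
the empty string otherwise. Only $O(LK/\Delta)$ blocks have an endpoint with
error at least $\Delta/4$. The other blocks correspond to disjoint subpaths. If
one of them has $p_a-p_{a-1}>2\Delta$, its subpath contains more than $\Delta/2$
edits, and this happens at most $2k/\Delta$ times. In each of these exceptional
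cases, remove all of $X_a$ and add $Y_a$, using trims of total length at most
$3\Delta$. Every other $X_a$ becomes $Y_a$ after trims of lengths $\err_{a-1}$
and $\err_a$, followed by the edits on its subpath. The trims have total length
$O(LK)=O(kL^{12})$.
\end{proof}

\section{Exact Reconstruction}\label{sec:exact}

In this section we complete the proof of Theorem~\ref{th:exchange}, using a
constant number of syndromes of $O(kL)$ bits each.

\subsection{High Level Description}

Let $G=wL^{40}$, which divides $n$, and partition $x$ into \emph{cells} of length
$G$. We follow the two stages of~\cite{CJLW22}. In the first, Bob recovers all but
$O(k)$ cells. Both parties cut their blocks at positions determined by the
nearby content. The cuts are more than $L^{12}$ apart, so the trims of
Theorem~\ref{th:coarse} disturb only $O(k)$ pieces. Within a block, a piece can be
named by its first gram, which has $O(L)$ bits.

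In the second stage, the length of the $O(k)$ wrong intervals shrinks by a factor
of $\sqrt L$ per level, so it reaches $w$ after $80$ levels. This branching
factor requires tags much shorter than $L$ bits. One part of a tag excludes wrong
matches at small shifts, and the other limits them at large shifts.

Throughout, $f_u$ is the polynomial of degree less than $w$ whose coefficients
are the bits of a gram $u$. Each field has a fixed ordering.

\subsection{Recovering Most Cells}

\begin{lemma}\label{l:cells}
With $O(kL)$ bits in addition to the sketch of Theorem~\ref{th:coarse}, Bob can
compute $\hat x\in\bits^n$ that differs from $x$ in $O(k)$ cells.
\end{lemma}

\begin{proof}
Let $W=L^{12}$. We define the cuts by one step of Linial's color
reduction~\cite{L92}, over the field of size $L^{14}>2Ww$. Let $z$ be any string,
and suppose its grams at $j-W,\ldots,j+W$ exist and are distinct. Let $\alpha$ be
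the first field element at which $f_{\gram zj}$ differs from the polynomials of
the other $2W$ grams. The \emph{color} of $j$ is $(\alpha,f_{\gram zj}(\alpha))$.
There are at most $L^{28}$ colors, ordered lexicographically, and colored
positions within distance $W$ have different colors.

Position $i$ is an \emph{anchor} if the grams at $i-2W,\ldots,i+2W$ exist and are
distinct, and $i$ has the smallest color within distance $W$. Anchors are more
than $W$ apart. For consecutive anchors $i<i'$, call the string $z[i,i'+w)$ a
\emph{link}, and call $(\gram zi,\gram z{i'},i'-i)$ its \emph{record}.

A link survives any change that leaves $z[i-2W,i'+2W+w)$ intact. Hence an edit
destroys or creates $O(1)$ links, and a trim of length $\lambda$ destroys or
creates $O(1+\lambda/W)$ links. Label each link and record of $X_a$ and $Y_a$ by
$a$. By Theorem~\ref{th:coarse}, the two parties' sets of labeled links differ in
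$O(k+M+kL^{12}/W)=O(k)$ elements, and so do their sets of labeled records. The
latter lie in a universe of size $M2^{O(L)}\le k2^{O(L)}$. Applying
Theorem~\ref{th:hamming} to indicator vectors, Bob learns all of Alice's records
from $O(kL)$ bits.

Call $X_a$ \emph{clean} if its grams are distinct. By Lemma~\ref{l:repeats}, the
other blocks have total length at most $k$. In a clean block, start at distance
at least $G/4$ from both ends, and repeatedly move by at most $W$ to a position
of smaller color. This reaches an anchor within distance $L^{28}W=G/w$. The
anchors thus cut a clean block into pieces of length at most $G$.

Using $O(ML)$ more bits, Alice says which blocks are clean, and sends the
position and gram of the first anchor in each. Since grams in a clean block are
distinct, Bob can follow the records and find the positions of all its anchors.
He fills the piece between two consecutive anchors from any link of his own with
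the same labeled record. Everything else is filled with zeros.

A piece between anchors is wrong only if Bob lacks Alice's link, or uses a link
that she does not have. Each of his links is used at most once, so $O(k)$ such
pieces are wrong. Adding the $2M$ end pieces and the blocks that are not clean
leaves $O(k)$ wrong cells.
\end{proof}

\subsection{Recovering the Remaining Cells}

\begin{lemma}\label{l:finish}
Given $y$ and a string $\hat x\in\bits^n$ that differs from $x$ in $O(k)$ cells,
Bob can recover $x$ from a sketch of $O(kL)$ bits.
\end{lemma}

We describe the protocol and then bound its errors. For each cell, let $\alpha$
be the first element of the field of size $G^4$ at which the polynomials of all
distinct grams, in the union of the cell and its neighbors, take distinct values.
It exists because $(3G)^2w<G^4$. The values computed from $\hat x$ are wrong for
$O(k)$ cells, so Bob learns all the true values from one syndrome of $O(kL)$ bits.

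At level $j=0,\ldots,80$, partition $x$ into \emph{segments} of length
$B=G/L^{j/2}\ge w$, each identified with its starting position $c$. Let
$s=64\log G\le w$. For a gram $u$, define
\[
  \tau_c(u)=\big(u[0,s),\ f_u(\alpha)\big),
\]
where $\alpha$ belongs to the cell of $c$. The \emph{tag} of segment $c$ is
$\tau_c(\gram xc)$, and it has $O(\log L)$ bits.

Suppose that Bob's string is wrong in $O(k)$ segments of level $j-1$. The
$\sqrt L$ tags of level $j$ inside a segment of level $j-1$ form one symbol of
$O(L)$ bits. So one syndrome of $O(kL)$ bits gives him all tags of level $j$. He
then matches as many segments $c$ as possible to substrings $y[p_c,p_c+B)$,
subject to three conditions:
\begin{itemize}
\item the substrings are disjoint and appear in the order of their segments;
\item $\tau_c(\gram y{p_c})$ equals the tag of $c$; and
\item the sequence of shifts $p_c-c$ has variation at most $k$.
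\end{itemize}
Here the \emph{variation} of $v_1,v_2,\ldots$ is $|v_1|+\sum_t|v_{t+1}-v_t|$. A
dynamic program over the last match and the variation spent finds such a
matching. Bob copies the matched substrings into their segments, and fills the
others with zeros.

\begin{claim}\label{c:level}
The new string is wrong in at most $10k$ segments of level $j$.
\end{claim}

\begin{proof}
Call a substring of $x$ or $y$ \emph{intact} if it is consumed by consecutive
diagonal steps. The intact segments of $x$ give a feasible matching, so Bob leaves
at most $k$ segments unmatched. At most $k$ of his substrings are not intact.
Each of the others equals $x[q_c,q_c+B)$, where $(q_c,p_c)$ is on the path, and
these substrings of $x$ are disjoint and in order. Put $d_c=q_c-c$. Since
$d_c=(q_c-p_c)+(p_c-c)$, this sequence has variation at most $2k$.

If $d_c=0$ the segment is correct. If $0<|d_c|\le L$, the choice of $\alpha$
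forces $\gram xc=\gram x{q_c}$, and by Lemma~\ref{l:repeats} this happens at most
$k$ times. So all but $3k$ segments have either $d_c=0$ or $|d_c|>L$. Let
$c_1<\cdots<c_r$ be those with $|d_c|>L$. It remains to show $r\le7k$, and we may
assume $r\ge1$. Then $L<2k$, so $6\log n\le6(L+\log k)\le18k$.

The first parts of the tags give a self-matching of $x$ with $sr$ pairs. With
$g_t=(c_{t+1}-c_t)/B$, its cost is at most
\[
  \sum_{t<r}\Big(2\log(g_tB)+|d_{c_{t+1}}-d_{c_t}|\Big)
  \le2r\log G+2k+2\sum_{t<r}\log g_t .
\]
Over the gaps that contain no segment with $d_c=0$, we have
$\sum\log g_t\le\sum(g_t-1)\le3k$. Each other gap uses variation more than $2L$,
so there are at most $k/L$ of them. Over those,
$\sum\log g_t\le\sum(L+g_t/2^L)\le k+n/2^L\le2k$. The cost is therefore at most
$2r\log G+12k$, and~\eqref{eq:generic} gives
\[
  64\,r\log G\le32\,r\log G+192k+18k .
\]
Hence $r\le7k$.
\end{proof}

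After level $80$, at most $10k$ segments of length $w=O(L)$ are wrong, and a last
syndrome corrects them. We have used $82$ syndromes of $O(kL)$ bits each, which
proves Lemma~\ref{l:finish}. Every part of the sketch is computed from $x$ alone,
so Theorem~\ref{th:exchange} follows from Theorem~\ref{th:coarse} and
Lemmas~\ref{l:cells} and~\ref{l:finish}.

\section{Generic Strings Suffice for Coding}\label{sec:code}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For $k>n/2$ use Theorem~\ref{th:SZ}. Otherwise let $n'\in[n,2n)$ be a power of
two. Given a message $\mu$, the encoder tries the masks of Lemma~\ref{l:mask}
until $x=(\mu\,0^{n'-n})\oplus\nu$ is generic. It forms a header from the index of
$\nu$ and the sketch of Theorem~\ref{th:exchange} for $x$ and $2k$, padded to a
fixed length. Since $\log n\le k\log(2n/k)$, this length is $O(k\log(2n/k))$. The
codeword is $x[0,n)$, followed by the header encoded against $2k$ edits by
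Theorem~\ref{th:SZ}. Its redundancy is $O(k\log(2n/k))$.

The decoder splits the received word after $n$ bits, which is within $k$
positions of the image of the true boundary. Each part is thus within $2k$ edits
of the corresponding part of the codeword. The second part yields the header,
hence $\nu$, and hence $x[n,n')$. Appending $x[n,n')$ to the first part gives a
string $y$ with $\ED(x,y)\le2k$. The decoder recovers $x$ by
Theorem~\ref{th:exchange} and removes the mask.
\end{proof}

\section{Future Directions}

Theorem~\ref{th:exchange} does not cover all strings. It leaves open whether
deterministic polynomial-time document exchange is possible with $O(k\log(2n/k))$
bits for arbitrary $x$, which would give systematic codes with this redundancy.
Our synchronization uses the fact that a window contains many distinct grams,
and this fails for repetitive strings.

The constant in the redundancy and the exponent of the running time are very
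large, and the construction is not practical. It would be interesting to attain
the same order of redundancy in near-linear time, and to bring its leading
constant close to that of greedy codes.

\end{document}
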